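\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Minimal graphs of superlinear growth]{Bernstein Theorems for Minimal Graphs \\ of Superlinear Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bernstein theorems for the minimal surface equation under growth conditions on the solution, with no condition on its gradient. An entire solution on $\R^8$ which is bounded on one side by a quadratic polynomial is affine. On $\R^n$, $n\ge 9$, the same holds with an explicit exponent $\beta_n>1$ in place of $2$. If the tangent cylinders at infinity have regular, strictly stable and strictly minimizing cross sections, we obtain the optimal exponent.
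\end{abstract}

\maketitle

\section{Introduction}

Entire solutions of the minimal surface equation
\begin{equation}\label{MSE}
\operatorname{div}\frac{Du}{\sqrt{1+|Du|^2}}=0\qquad\text{on }\R^n
\end{equation}
are affine for $n\le7$ \cite{Ss}, and need not be affine for $n\ge 8$ \cite{BDG}. This leaves the problem of how slowly a non-affine solution can grow. For the gradient the problem is well understood. Moser \cite{Mo} excluded bounded gradient, Caffarelli-Nirenberg-Spruck \cite{CNS} excluded $|Du|=o(|x|^{1/2})$, and Ecker-Huisken \cite{EH} excluded $|Du|=o(\sqrt{|x|^2+u^2})$. Simon \cite{S3} found the exponent
\begin{equation}\label{alpha}
\alpha_n=\frac{n-3-\sqrt{n^2-10n+17}}{2},
\end{equation}
which is attained by the examples in \cite{BDG}. An anisotropic gradient growth theorem was recently proved by Yang \cite{Y}.

Less is known about $u$ itself. Bombieri-De Giorgi-Miranda \cite{BDM} showed that a solution with $u\ge-\Lambda(1+|x|)$ is affine. The example of \cite{BDG} on $\R^8$ grows cubically, and the Ecker-Huisken theorem raises the question whether subquadratic growth of $u$ already forces flatness. The interior gradient estimate is exponential in $R^{-1}\sup_{B_R}|u|$, so it does not reduce this question to the results above. The best exponent that we can extract from the literature comes from the integral estimate in \cite{S3}. It excludes growth of order less than $n/(n-\alpha_n)$, which is $4/3$ for $n=8$; see Remark \ref{old}. Here we answer the question affirmatively for $n=8$ and improve the exponent in every dimension.

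In \S 2 we use the vertical component $w$ of the Gauss map. It is a positive Jacobi field, and its integral over the part of the graph between two horizontal hyperplanes is the Lebesgue measure of the slab $\{|u|<h\}\subset\R^n$. If $u$ grows slowly, this slab is thick near the origin, while Simon's estimate makes it thin at distance $h$. We show that at the intermediate scales the slab is described by a positive Jacobi field on a cone in $\R^n$, see Proposition \ref{lin}. This limits the rate at which it can become thin.

In \S 3 we assume that the cross sections of the tangent cylinders at infinity are regular, strictly stable and strictly minimizing. Theorem \ref{T1} shows that $u$ then has growth order at least $1+\alpha_n$, which is optimal. Solutions with such tangent cylinders were studied and constructed by Simon \cite{S2}. For the Simons cone, Y. Wang \cite{YW} has proved that the solution is unique up to similarity.

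In \S 4 we make no assumption on the tangent cylinders. Put
\begin{equation}\label{beta}
\beta_n=\frac{n-2-\alpha_n}{n-2-2\alpha_n},\qquad\text{so that}\quad \beta_8=2,\quad \beta_9=\sqrt2 .
\end{equation}
We prove that there is $\delta=\delta(n)>0$ such that an entire solution with $u\ge-\Lambda(1+|x|)^{\beta_n+\delta}$ is affine. It is also enough that $|u|\le\Lambda(1+|x|)^{\beta_n+\delta}$ on some open cone; see Theorem \ref{T2} and Corollary \ref{Bern}. For $n\ge9$ we have $\beta_n<2$, so in those dimensions the subquadratic question is settled only under the hypothesis of \S 3.

Two lemmas on minimizing cones, obtained by known methods, are proved in the appendix.

\section{Gauss maps and slabs of minimal graphs}

Throughout, $n\ge8$ and $u$ is a non-affine solution of \eqref{MSE}. We add a constant so that $u(0)=0$. Let
$$E=\{(x,t)\in\R^n\times\R:\ t<u(x)\},\qquad M=\partial E,\qquad e=(0,\dots,0,1).$$
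Open balls in $\R^n$ and $\R^{n+1}$ are denoted by $B_r(x)$ and $\BB_r(X)$, and the center is omitted if it is the origin. The Jacobi operator of a minimal hypersurface is $L=\Delta+|A|^2$.

The Gauss map $N:M\to S^n$ is harmonic and takes values in the open upper hemisphere. Composing it with the height function gives
\begin{equation}\label{w}
w:=\langle N,e\rangle=(1+|Du|^2)^{-1/2}>0,\qquad L_Mw=0 .
\end{equation}
Since $w$ is the Jacobian of the projection of $M$ onto $\R^n$,
\begin{equation}\label{proj}
\int_M\Psi\,w\,d\HH^n=\int_{\R^n}\Psi(x,u(x))\,dx .
\end{equation}

By a \emph{minimizer} we mean an open set which locally minimizes perimeter in the whole Euclidean space. The set $E$ is a minimizer. We use the standard theory \cite{G} freely. In particular, a sequence of minimizers has a subsequence converging in $L^1_{loc}$ to a minimizer. The boundaries then converge locally in Hausdorff distance, and smoothly with multiplicity one near regular points of the limit. We also need the following results.

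\smallskip
\noindent{\bf (A)} (\cite[Ch.~17]{G}, \cite{S2}.) Every sequence $r_j\to\infty$ has a subsequence along which $r_j^{-1}E\to F\times\R$, where $F\subset\R^n$ is a minimizer and $\CC=\partial F$ is a cone which is not a hyperplane.

\smallskip
\noindent{\bf (B)} (\cite{BG}.) The boundary of a minimizer has connected regular part. If $f>0$ is superharmonic on $M$, then for all $X\in M$ and $r>0$,
$$\int_{M\cap\BB_r(X)}f\le c(n)\,r^n\inf_{M\cap\BB_r(X)}f .$$

\smallskip
\noindent{\bf (C)} (\cite{S1}.) If $G_1\subset G_2$ are minimizers and $\partial G_1\cap\partial G_2\neq\emptyset$, then $G_1=G_2$.

\smallskip
\noindent{\bf (D)} (\cite{S3}.) For each $\gamma<\alpha_n$ we have $\int_{M\cap\BB_R}w=O(R^{n-\gamma})$ as $R\to\infty$.

\smallskip
Let $\FF$ be the set of all $F$ arising in (A). It is compact and connected in $L^1_{loc}$, being the limit set of a continuous precompact curve. We call the cones $\partial F$, $F\in\FF$, the \emph{cross sections} of $u$. By the density estimates, $|F\cap B_1|$ and $|B_1\setminus F|$ are bounded below by a positive dimensional constant.

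For $h\ge0$ define
$$d(h)=\min\Big\{r\ge0:\ \max_{|x|\le r}u\ge h\ \text{ and }\ \min_{|x|\le r}u\le-h\Big\}.$$
Every cylinder $\CC\times\R$ contains the points $\pm2e$. So by (A) the distance from $\pm2he$ to $M$ is $o(h)$. Hence $d$ is finite and nondecreasing, and
\begin{equation}\label{small}
d(h)\to\infty,\qquad d(h)/h\to0\qquad\text{as }h\to\infty .
\end{equation}
Each value in $[-h,h]$ is taken by $u$ at a point with $|x|\le d(h)$. At scales much larger than $d(h)$ the graph looks the same at all these heights.

\begin{lem}\label{same}
Let $h_j\ge0$, $r_j\to\infty$, $d(h_j)/r_j\to0$ and $r_j^{-1}E\to F\times\R$. Then for any $t_j\in[-h_j,h_j]$,
\begin{equation}\label{same1}
r_j^{-1}(E-t_je)\to F\times\R .
\end{equation}
Moreover, for large $j$ we have $u(r_j\,\cdot)>h_j$ on any given compact subset of $F$, and $u(r_j\,\cdot)<-h_j$ on any given compact subset of $\R^n\setminus\overline F$.
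\end{lem}

\begin{proof}
Pass to a subsequence along which the $t_j$ have one sign and the sets in \eqref{same1} converge to a minimizer $G$. The vertical translates of $E$ are nested, so $G\subset F\times\R$ or $G\supset F\times\R$. Choose $x_j$ with $u(x_j)=t_j$ and $|x_j|\le d(h_j)$. The boundary points $(x_j/r_j,0)$ tend to $0$, so $0\in\partial G$. By (C), $G=F\times\R$. The last assertion follows from the choices $t_j=\pm h_j$ and the Hausdorff convergence of the boundaries.
\end{proof}

Let $\beta>0$. We say that $u$ \emph{outgrows} $|x|^\beta$ if, for every $\Lambda>0$,
\begin{align*}
\lim_{R\to\infty}R^{-n}\big|\{x\in B_R:\ |u(x)|\le\Lambda(1+|x|)^\beta\}\big|&=0,\\
\liminf_{R\to\infty}R^{-n}\big|\{x\in B_R:\ \pm u(x)>\Lambda(1+|x|)^\beta\}\big|&>0\quad\text{for both signs.}
\end{align*}
This property is unchanged when a constant is added to $u$. We call a height $h>0$ \emph{good} if $d(h)\le2d(h/2)$.

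\begin{lem}\label{reduce}
Let $0<\theta\le1$, and suppose that $d(h)\le h^\theta$ for all sufficiently large good $h$. Then $u$ outgrows $|x|^\beta$ for every $\beta\in(0,1/\theta)$.
\end{lem}

\begin{proof}
Let $h$ be large. By \eqref{small} there is a least $k\ge1$ such that $2^kh$ is good. Then
$$2^{k-1}d(h)\le d(2^{k-1}h)\le d(2^kh)\le2^{k\theta}h^\theta,$$
so $d(h)\le2h^\theta$. Given $R_j\to\infty$, put $h_j=\Lambda(1+R_j)^\beta$. Then $d(h_j)/R_j\to0$. By Lemma \ref{same}, along a subsequence the sets $R_j^{-1}\{u>h_j\}$ and $R_j^{-1}\{u<-h_j\}$ converge in $L^1_{loc}$ to some $F\in\FF$ and to its complement. Both assertions follow.
\end{proof}

Fix $\ep\in(0,1)$ and an integer $p\ge4n/\ep$. Put $\zeta(s)=\max\{1-s^2,0\}$ and $\eta=\zeta^p\in C^2_c(\R)$. We measure the slab $\{|u|<h\}$ by
\begin{equation}\label{V}
V_h(r)=\int_{B_r}\eta(u/h)\,dx .
\end{equation}
By \eqref{proj},
\begin{equation}\label{upper}
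V_h(r)\le\int_{M\cap\BB_{2h}}w\qquad\text{for }r\le h .
\end{equation}
For a lower bound, let $\ell=d(h/2)$. By the definition of $d$, either $u<h/2$ on all of $B_\ell$ or $u>-h/2$ on all of $B_\ell$. By (A) and Lemma \ref{same} with $h_j=0$, each of $\{u>0\}$ and $\{u<0\}$ fills a definite fraction of $B_\ell$ when $\ell$ is large. So $\{|u|<h/2\}$ does too. Hence there is $c=c(n,p)>0$ with
\begin{equation}\label{lower}
V_h(d(h))\ge c\,d(h)^n\qquad\text{for all large good }h .
\end{equation}

\begin{rem}\label{old}
Inequalities \eqref{upper}, \eqref{lower} and {\rm(D)} give $d(h)^n=O(h^{n-\gamma})$ for good $h$ and every $\gamma<\alpha_n$. This yields the exponent $n/(n-\alpha_n)$ mentioned in the introduction. It takes no account of the growth of $V_h$ between the radii $d(h)$ and $h$.
\end{rem}

A sequence $(h_j,r_j)$ is called \emph{admissible} if the $h_j$ are good and
$$h_j\to\infty,\qquad r_j/d(h_j)\to\infty,\qquad r_j\le h_j^{1-\ep}.$$
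For such a sequence we define measures $m_j$ on $\R^n$ by
$$\int f\,dm_j=\frac1{V_{h_j}(r_j)}\int_{\R^n}f(x/r_j)\,\eta(u(x)/h_j)\,dx .$$
Thus $m_j(B_K)=V_{h_j}(Kr_j)/V_{h_j}(r_j)$. In the next proof (B) prevents concentration on the singular set, a device which goes back to \cite{S1}.

\begin{pro}\label{lin}
Every admissible sequence has a subsequence along which $r_j^{-1}E\to F\times\R$ and $m_j$ converges weakly to a Radon measure $m$ supported on $\CC=\partial F$. On $\reg\CC$ we have $m=\varphi\,\HH^{n-1}$, where $\varphi$ is smooth, $\varphi>0$ and $L_\CC\varphi=0$.
\end{pro}

\begin{proof}
Choose a subsequence as in (A). We drop the index from $h_j,r_j$ and put $\tau=2r/h\le2h^{-\ep}$. By the choice of $p$ and by \eqref{lower},
\begin{equation}\label{err}
\tau\to0,\qquad \tau^{p/4}r^n\le2^{p/4},\qquad V_h(r)\to\infty .
\end{equation}

Let $K\ge1$, and let $U=B_\sigma(y)\subset B_K$ with $y\in\CC$ and $\sigma\le1$. We first show that
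\begin{equation}\label{noconc}
m_j(B_K)\le c\,m_j(U)+o(1),
\end{equation}
where $c$ denotes constants independent of $j$. For $|t|\le h$ choose $X_t=(x_t,t)\in M$ with $|x_t|\le d(h)\le r$. Then $B_{Kr}\times(t-r,t+r)\subset\BB_{(K+2)r}(X_t)$. By Lemma \ref{same} the distance from $(ry,t)$ to $M$ is $o(r)$, uniformly for $|t|\le h$. By the monotonicity formula, $M\cap(rU\times(t-r,t+r))$ therefore has area at least $r^n/c$. We apply (B) to $w$ on $\BB_{(K+2)r}(X_t)$ and use \eqref{proj} to get
$$\big|\{x\in B_{Kr}:|u-t|<r\}\big|\le c\,\big|\{x\in rU:|u-t|<r\}\big| .$$
Multiplying by $\eta(t/h)/(2r)$ and integrating in $t$ gives
$$\int_{B_{Kr}}\tilde\eta(u)\le c\int_{rU}\tilde\eta(u),\qquad \tilde\eta(s):=\frac1{2r}\int_{s-r}^{s+r}\eta(t/h)\,dt .$$
Since $\zeta$ is $2$-Lipschitz,
$$\tilde\eta(s)\le2^p\big(\eta(s/h)+\tau^p\big),\qquad \eta(s/h)\le2^p\big(\tilde\eta(s)+\tau^p\big).$$
Now \eqref{noconc} follows from \eqref{err}.

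The choice $U=B_1$ shows that the $m_j$ are locally bounded, so a subsequence converges to a Radon measure $m$. By Lemma \ref{same} it is supported on $\CC$. As $m_j(B_K)\ge1$, inequality \eqref{noconc} also shows that every point of $\CC$ lies in the support of $m$.

Next take $f\in C_c^\infty(\R^n\setminus\sing\CC)$ and put $\Psi(x,t)=f(x/r)\eta(t/h)$. By \eqref{w} and \eqref{proj},
\begin{equation}\label{weak}
0=\int_Mw\,L_M\Psi=\int_{\R^n}(L_M\Psi)(x,u(x))\,dx .
\end{equation}
Since $M$ is minimal, $\Delta_M\Psi=\tr_{TM}D^2\Psi$. Regarding $f$ as a function on $\R^{n+1}$ which is independent of $t$, we find
\begin{equation}\label{expand}
r^2L_M\Psi=\eta\,\big[\tr_{TM}(D^2f)(x/r)+r^2|A_M|^2f(x/r)\big]+O(\tau\zeta^{p-2}).
\end{equation}
Here $\eta$ and $\zeta$ are evaluated at $u/h$, and the error vanishes unless $x/r\in\operatorname{supp}f$. Distinguishing the cases $\zeta\ge\tau^{1/4}$ and $\zeta<\tau^{1/4}$, we see that
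$$\tau\zeta^{p-2}\le\tau^{1/2}(\eta+\tau^{p/4}).$$
By \eqref{err} and the local bound on $m_j$, the error contributes $o(V_h(r))$ to the integral of \eqref{expand}.

Extend $L_\CC f$, which vanishes near $\sing\CC$, from $\CC$ to a function $g\in C_c(\R^n)$. Suppose $|u(x_j)|\le h_j$ and $x_j/r_j\to y$. Then $y\in\CC$, and the bracket in \eqref{expand} at $x_j$ tends to $g(y)$. This is trivial if $y\in\sing\CC$. If $y\in\reg\CC$, it follows from the smooth convergence in \eqref{same1} with $t_j=u(x_j)$. Thus the bracket equals $g(x/r)+o(1)$, uniformly for $|u(x)|\le h$ and bounded $x/r$. Multiplying \eqref{weak} by $r^2/V_h(r)$ and passing to the limit gives
$$\int L_\CC f\,dm=0 .$$
By Weyl's lemma $m$ has a smooth density $\varphi\ge0$ on $\reg\CC$ with $L_\CC\varphi=0$. It vanishes on no open set, so $\varphi>0$ by the strong maximum principle.
\end{proof}

\section{Rigidity results for strict cross sections}

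Let $\CC$ be a minimizing hypercone in a Euclidean space, and let $\Sigma$ be the regular part of its link. Define
\begin{equation}\label{mu}
\mu(\CC)=\sup\Big\{\int_\Sigma\big(|A_\Sigma|^2\psi^2-|\nabla\psi|^2\big):\ \psi\in C_c^\infty(\Sigma),\ \int_\Sigma\psi^2=1\Big\}.
\end{equation}

Suppose now that $\CC\subset\R^n$ is regular, that is, $\sing\CC=\{0\}$. Then $-\mu(\CC)$ is the lowest eigenvalue of $-\Delta_\Sigma-|A_\Sigma|^2$. It is simple, with eigenfunction $\psi_1>0$, and $n-2\le\mu(\CC)\le(n-3)^2/4$ by \cite{Ss}. Let $\alpha(\CC)$ be the smaller root of
$$\alpha(n-3-\alpha)=\mu(\CC).$$
Then $\alpha(\CC)\ge\alpha_n$. Hardt and Simon proved the following.

\smallskip
\noindent{\bf (E)} (\cite[Theorem 2.1]{HS}.) Each component $F$ of $\R^n\setminus\CC$ contains a minimizer $F'$ with smooth boundary at distance $1$ from the origin, and $\lambda F'\subset F'$ for $\lambda\ge1$. Every nonempty minimizer contained in $F$ is either $F$ or a dilate of $F'$.

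\smallskip
We call $\CC$ \emph{strict} if it is regular, strictly stable and strictly minimizing. Strict stability means $\alpha(\CC)<(n-3)/2$. In that case, by \cite[\S3]{HS}, strict minimality means that on both sides $\partial F'$ is near infinity a normal graph over $\CC$ of height comparable to $|x|^{-\alpha(\CC)}$. So for a strict cone there is $c>0$ with
\begin{equation}\label{leaf}
|(F\setminus F')\cap B_K|\ge cK^{n-1-\alpha(\CC)}\qquad\text{for large }K .
\end{equation}

For the rest of this section we assume that all cross sections of $u$ are strict. Convergence in $\FF$ is then smooth on the links, so $\alpha(\partial F)$ is continuous on $\FF$. Let $\alpha_*\ge\alpha_n$ be its minimum. We take $\ep$ so small that
\begin{equation}\label{eps}
\ep<n-3-2\alpha(\partial F)\qquad\text{for all }F\in\FF .
\end{equation}
The cross section need not be unique, so we let the exponent vary with the scale. Fix a metric for $L^1_{loc}$ convergence. For $k\ge0$ choose $F_k\in\FF$ with $F_k\times\R$ nearest to $2^{-k}E$, and put $a(r)=\alpha(\partial F_k)$ for $2^k\le r<2^{k+1}$. If $r_j\to\infty$ and $r_j^{-1}E\to F\times\R$, then
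\begin{equation}\label{slow}
a(Kr_j)\to\alpha(\partial F)\qquad\text{locally uniformly in }K\in(0,\infty).
\end{equation}
In particular $a(Kr)-a(r)\to0$ as $r\to\infty$, locally uniformly in $K$.

We begin with a version of Simon's estimate (D) which keeps track of $a$.

\begin{lem}\label{decay}
For all large $h$,
$$\log\int_{M\cap\BB_{2h}}w\le(n+3\ep)\log h-\int_1^ha(s)\frac{ds}s .$$
\end{lem}

\begin{proof}
Let $\CC$ be a cross section and $\alpha=\alpha(\CC)$. The function $\chi=|x|^{-\alpha}\psi_1(x/|x|)$ is a homogeneous Jacobi field on $\reg\CC\times\R$. So on the link of this cone $(\Delta+|A|^2)\chi=\alpha(n-2-\alpha)\chi$. Let $\xi$ be a cut-off function at distance $\sigma$ from the two singular points $\pm e$ of the link. Then $\int\chi^2|\nabla\xi|^2=O(\sigma^{n-3-2\alpha})\to0$ as $\sigma\to0$. Testing \eqref{mu} with $\xi\chi$ yields
\begin{equation}\label{mucyl}
\mu(\CC\times\R)\ge\alpha(n-2-\alpha).
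\end{equation}

Put $I(r)=\inf_{M\cap\BB_r}w$. We claim that there is $K_0$ such that for each $r\ge K_0$ some $K\in[2,K_0]$ satisfies $I(Kr)\le K^{-a(r)+\ep}I(r)$. Otherwise there are $r_j\to\infty$ for which this inequality fails for all $K\in[2,j]$. By (B) the functions $w(r_j\,\cdot)/I(r_j)$ on $r_j^{-1}M$ are locally bounded in $L^1$. By elliptic estimates a subsequence converges to a Jacobi field $\varphi$ on $\reg\CC\times\R$, for some cross section $\CC$. By \eqref{slow}, $\varphi\ge K^{-\alpha+\ep}$ in $\BB_K$ for all $K\ge2$. In view of \eqref{mucyl}, this contradicts the upper bound in Lemma \ref{ode}, applied with $k=n$ and $b=\alpha-\ep/2$.

Iterating the claim and using \eqref{slow}, we obtain
$$\log I(h)\le-\int_1^ha(s)\frac{ds}{s}+2\ep\log h$$
for large $h$. Finally $\int_{M\cap\BB_{2h}}w\le c\,h^nI(h)$ by (B).
\end{proof}

Put $q(r)=2^{\,n-1-a(r)-\ep}$ and consider the inequality
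\begin{equation}\label{doub}
V_h(2r)\ge q(r)\,V_h(r).
\end{equation}
The next lemma is of three-circles type.

\begin{lem}\label{persist}
There is $K_1\ge1$ such that, if $h\ge K_1$ is good, $K_1d(h)\le r\le h^{1-\ep}$ and \eqref{doub} holds at $r$, then \eqref{doub} holds at $2r$.
\end{lem}

\begin{proof}
Otherwise the implication fails along an admissible sequence. Let $\CC$, $m$ and $\varphi$ be given by Proposition \ref{lin}, and put $\alpha=\alpha(\CC)$.

Expand $\varphi(s\,\cdot)$ in eigenfunctions $\psi_i$ on the link. The coefficient of $\psi_1$ is a combination of $s^{-\alpha}$ and $s^{-(n-3-\alpha)}$. It is positive for all $s>0$, so both constants in the combination are nonnegative. For $i\ge2$ the coefficient of $\psi_i$ is a combination of two powers of $s$, with one exponent greater than $-\alpha$ and the other less than $-(n-3-\alpha)$. Since $\varphi>0$ and $|\psi_i|/\psi_1$ is bounded, it is dominated by a multiple of the first coefficient on $(0,\infty)$. Hence it vanishes. Allowing for an atom at the origin, we get
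$$m(B_s)=c_0+c_1s^{2+\alpha}+c_2s^{n-1-\alpha},\qquad c_0,c_1,c_2\ge0 .$$

Let $q=2^{\,n-1-\alpha-\ep}$. Spheres centered at $0$ have $m$-measure zero, so
$$m(B_1)=1,\qquad m(B_2)\ge q,\qquad m(B_4)\le q\,m(B_2).$$
The Cauchy-Schwarz inequality gives $m(B_2)^2\le m(B_1)m(B_4)\le q\,m(B_2)$. Hence $m(B_2)=q$ and equality holds, so exactly one of the $c_i$ is nonzero. Then $n-1-\alpha-\ep$ is one of the numbers $0$, $2+\alpha$, $n-1-\alpha$. This contradicts \eqref{eps}.
\end{proof}

Strict minimality is used only to start the iteration.

\begin{lem}\label{start}
There is $K_2$ such that, for every large good $h$, inequality \eqref{doub} holds at some $r_0\in[K_1d(h),K_2d(h)]$.
\end{lem}

\begin{proof}
Otherwise there are good $h_j\to\infty$ such that \eqref{doub} fails at $r=2^kK_1d_j$ for $0\le k\le j$, where $d_j=d(h_j)$. Put $\ell_j=d(h_j/2)\in[d_j/2,d_j]$. After passing to a subsequence and possibly replacing $u$ by $-u$, we may assume that $u<h_j/2$ on $B_{\ell_j}$ and $\ell_j^{-1}E\to F\times\R$. Let $\kappa=n-1-\alpha(\partial F)$. By \eqref{slow}, for each fixed $k$,
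\begin{equation}\label{st1}
\limsup_{j\to\infty}\,d_j^{-n}V_{h_j}(2^kK_1d_j)\le|B_{K_1}|\,2^{k(\kappa-\ep)} .
\end{equation}

Let $G_j(t)=\ell_j^{-1}\{u>t\}$. The functions $t\mapsto\int_{G_j(t)}\exp(-|y|)\,dy$ are monotone and uniformly bounded, and $h_j/\ell_j\to\infty$. So there are intervals
$$[t_j-T_j\ell_j,\ t_j+T_j\ell_j]\subset[h_j/2,\,3h_j/4],\qquad T_j\to\infty,$$
on which their oscillation tends to zero. Consequently a subsequence of $\ell_j^{-1}(E-t_je)$ converges to a vertical cylinder $G\times\R$, and $G_j(t_j)\to G$. Since $G\times\R$ is a minimizer, so is $G$.

By Lemma \ref{same}, $G_j(0)\to F$, so $G\subset F$. Moreover $G\cap B_1=\emptyset$. Thus (E) implies $G\subset F'$. On $\{0<u\le t_j\}$ we have $\eta(u/h_j)\ge\eta(3/4)$. Therefore, for every $K>0$,
$$\liminf_{j\to\infty}\,d_j^{-n}V_{h_j}(Kd_j)\ge2^{-n}\eta(3/4)\,|(F\setminus F')\cap B_K| .$$
By \eqref{leaf} this contradicts \eqref{st1} for $K=2^kK_1$ with $k$ large.
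\end{proof}

\begin{thm}\label{T1}
Let $u$ be a non-affine entire solution of \eqref{MSE} all of whose cross sections $\CC$ are strict, and let $\alpha_*=\min\alpha(\CC)\ge\alpha_n$. Then $u$ outgrows $|x|^\beta$ for every $\beta\in(0,1+\alpha_*)$.
\end{thm}

\begin{proof}
Let $h$ be large and good, let $d=d(h)$, and take $r_0$ from Lemma \ref{start}. Let $R$ be the first of the radii $2^kr_0$, $k\ge0$, which exceeds $h^{1-\ep}$. By \eqref{small}, $R\le h$. By Lemma \ref{persist}, inequality \eqref{doub} holds at all the preceding radii. Together with \eqref{lower} and \eqref{slow}, this gives
$$\log V_h(R)\ge n\log d+\int_d^h\big(n-1-a(s)\big)\frac{ds}s-c(n)\,\ep\log h .$$
The last term accounts for the $\ep$ in $q$, for the interval $[R,h]$, and for errors of size $o(\log h)$. Comparing with \eqref{upper} and Lemma \ref{decay}, we arrive at
$$(1+\alpha_*)\log d\le\log d+\int_1^da(s)\frac{ds}s\le\big(1+(c(n)+3)\ep\big)\log h .$$
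Since $\ep$ is arbitrarily small, Lemma \ref{reduce} applies with any $\theta\in\big(\frac{1}{1+\alpha_*},1\big)$.
\end{proof}

\begin{rem}
For even $n\ge8$ the solution in \cite{BDG} has the Simons cone as its cross section and has growth order $1+\alpha_n$; see also \cite{S2}. So the exponent in Theorem \ref{T1} cannot be increased. For $n=8$ we have $1+\alpha_8=3$.
\end{rem}

\section{Rigidity results for arbitrary cross sections}

In general a cross section may have a singular link, and it is not known to be strictly minimizing. We then use the fact that a positive Jacobi field on a cone cannot decay arbitrarily fast.

\begin{pro}\label{grow}
Let $0<b<(n-3)/2$, and suppose that $\mu(\CC)>b(n-3-b)$ for every cross section $\CC$ of $u$. Then $u$ outgrows $|x|^\beta$ whenever
$$0<\beta<\frac{n-2-b}{n-2-b-\alpha_n}.$$
\end{pro}

\begin{proof}
We claim that there is $K_0\ge2$ with the following property. If $h\ge K_0$ is good and $K_0d(h)\le r\le h^{1-\ep}$, then
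\begin{equation}\label{step}
V_h(Kr)\ge K^{2+b}\,V_h(r)\qquad\text{for some }K\in[2,K_0].
\end{equation}
Otherwise there is an admissible sequence with $m_j(B_K)<K^{2+b}$ for all $K\in[2,j]$. Proposition \ref{lin} then gives a cross section $\CC$ and a positive Jacobi field $\varphi$ on $\reg\CC$ with
\begin{equation}\label{toofast}
\int_{\reg\CC\cap B_K}\varphi\le m(B_K)\le K^{2+b}\qquad\text{for all }K\ge2 .
\end{equation}
Choose $b'\in(b,(n-3)/2)$ with $b'(n-3-b')<\mu(\CC)$. The lower bound in Lemma \ref{ode}, with $k=n-1$, yields $c>0$ such that
$$\int_{\reg\CC\cap B_K}\varphi\ge c\int_1^Ks^{n-2}\,s^{-(n-3-b')}\,ds=\frac{c}{2+b'}\big(K^{2+b'}-1\big).$$
This contradicts \eqref{toofast} for large $K$, and the claim is proved.

Let $h$ be large and good. Starting from $r_0=K_0d(h)$, we apply \eqref{step} as long as the radius does not exceed $h^{1-\ep}$. After finitely many steps, possibly none, we reach a radius $R>h^{1-\ep}$ with
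$$V_h(R)\ge(R/r_0)^{2+b}\,V_h(r_0).$$
Also $R\le K_0\max\{h^{1-\ep},d(h)\}\le h$ by \eqref{small}. Combining this with \eqref{lower}, \eqref{upper} and (D) gives
$$d(h)^{n-2-b}\,h^{(1-\ep)(2+b)}\le c\,h^{n-\alpha_n+\ep},$$
where $c$ is independent of $h$. Since $\ep$ is arbitrarily small, Lemma \ref{reduce} applies with any $\theta\in\big(\frac{n-2-b-\alpha_n}{n-2-b},1\big)$.
\end{proof}

A cone in $\R^n$ is called \emph{quadratic} if its link is a minimal Clifford hypersurface $S^k\times S^l$ with $k,l\ge1$ and $k+l=n-2$. For such a cone $\alpha(\CC)=\alpha_n<(n-3)/2$. Those quadratic cones which are minimizing are strictly minimizing \cite{HS,Li,La}, and hence strict.

\begin{thm}\label{T2}
For each $n\ge8$ there is $\delta=\delta(n)>0$ such that every non-affine entire solution of \eqref{MSE} outgrows $|x|^{\beta_n+\delta}$, where $\beta_n$ is given by \eqref{beta}.
\end{thm}

\begin{proof}
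Since $\FF$ is connected, Lemma \ref{gap} leaves two cases.

In the first case all cross sections are quadratic. By Theorem \ref{T1}, $u$ outgrows $|x|^\beta$ for all $\beta<1+\alpha_n$. As $n-2-2\alpha_n\ge2$, we have
$$1+\alpha_n>1+\frac{\alpha_n}{n-2-2\alpha_n}=\beta_n .$$

In the second case all cross sections satisfy $\mu(\CC)>b_n(n-3-b_n)$, where $b_n>\alpha_n$. By Proposition \ref{grow}, $u$ outgrows $|x|^\beta$ for all $\beta$ less than
$$1+\frac{\alpha_n}{n-2-b_n-\alpha_n},$$
and this number also exceeds $\beta_n$.

Both thresholds depend only on $n$, so the theorem follows.
\end{proof}

\begin{cor}\label{Bern}
Let $u$ be an entire solution of \eqref{MSE} with $n\ge8$, let $\beta\le\beta_n+\delta(n)$ and $\Lambda>0$. Suppose that one of the following conditions holds:
\begin{enumerate}
\item $u\ge-\Lambda(1+|x|)^\beta$ on $\R^n$;
\item $u\le\Lambda(1+|x|)^\beta$ on $\R^n$;
\item $|u|\le\Lambda(1+|x|)^\beta$ on a set of positive upper density at infinity, for instance on a nonempty open cone.
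\end{enumerate}
Then $u$ is affine. In particular, an entire solution on $\R^8$ which is bounded on one side by a quadratic polynomial is affine.
\end{cor}

\begin{rem}
The constant $\delta$ comes from a compactness argument and is not explicit. We do not know whether Theorem \ref{T2} holds for all exponents less than $1+\alpha_n$. Minimizing cones in $\R^8$ have smooth links. So, by Theorem \ref{T1}, a non-affine solution on $\R^8$ of growth order less than $3$ would produce a minimizing cone which is not strictly stable or not strictly minimizing.
\end{rem}

\section{Appendix}

The first lemma is proved by testing a Jacobi field against a Dirichlet eigenfunction of the link, as in \cite{S3}, \cite[Appendix A]{ZW} and \cite[Appendix B]{CMS}.

\begin{lem}\label{ode}
Let $\CC$ be a $k$-dimensional minimizing hypercone, and let $\Sigma$ be the regular part of its link. Suppose $0<b<(k-2)/2$ and $b(k-2-b)<\mu(\CC)$. Then there is a bounded function $\psi\ge0$, $\psi\not\equiv0$, with compact support in $\Sigma$, which has the following property. For every positive Jacobi field $\varphi$ on $\reg\CC$, the function $W(s)=\int_\Sigma\varphi(s\omega)\psi(\omega)\,d\omega$ satisfies
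$$W(1)\,s^{-(k-2-b)}\le W(s)\le W(1)\,s^{-b}\qquad\text{for }s\ge1 .$$
\end{lem}

\begin{proof}
By \eqref{mu} there is a smooth connected domain $\Omega\Subset\Sigma$, possibly without boundary, whose first Dirichlet eigenfunction $\psi>0$ satisfies $(\Delta_\Sigma+|A_\Sigma|^2)\psi=\mu'\psi$ with $\mu'\ge b(k-2-b)$. Extend $\psi$ by zero. Its outer normal derivative on $\partial\Omega$ is nonpositive. So $L_\CC\varphi=0$ and Green's formula give
$$W''+\frac{k-1}{s}W'+\frac{b(k-2-b)}{s^2}W\le0 .$$
For $Z=s^bW$ this reads $(s^{k-1-2b}Z')'\le0$. Thus $Z$ is a positive concave function of $\sigma=s^{-(k-2-2b)}\in(0,\infty)$. For such a function $Z$ is nondecreasing and $Z/\sigma$ is nonincreasing in $\sigma$. Hence $\sigma W(1)\le Z\le W(1)$ for $\sigma\le1$, which is the assertion.
\end{proof}

The second lemma rests on the eigenvalue estimate of Simons \cite{Ss}. Its equality case is due to Wu and Perdomo, and Zhu extended both statements to singular links.

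\smallskip
\noindent{\bf (F)} (\cite[Theorem 1.1]{Z}.) A minimizing hypercone $\CC\subset\R^n$ which is not a hyperplane satisfies $\mu(\CC)\ge n-2=\alpha_n(n-3-\alpha_n)$, with equality if and only if it is quadratic.

\begin{lem}\label{gap}
In the space of non-flat minimizing hypercones in $\R^n$, the quadratic ones form an open and closed subset. There is $b_n\in(\alpha_n,(n-3)/2)$ such that all the others satisfy $\mu(\CC)>b_n(n-3-b_n)$.
\end{lem}

\begin{proof}
The space is compact, by the compactness and regularity theorems for minimizers. The quadratic cones form finitely many $O(n)$-orbits, so they form a closed set. All Jacobi fields of a minimal Clifford hypersurface are induced by rotations (see \cite{AA}). By the implicit function theorem, every minimal hypersurface smoothly close to it is therefore a rotated copy of it. If minimizing cones converge to a quadratic cone, their links converge smoothly. This proves openness.

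If the second assertion failed, there would be non-quadratic cones $\CC_j\to\CC$ with $\mu(\CC_j)\to n-2$. A test function in \eqref{mu} for $\CC$ can be transplanted to $\CC_j$, because the convergence is smooth on its support. So $\mu(\CC)\le n-2$, and $\CC$ is quadratic by (F). This contradicts openness.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} W. K. Allard and F. J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. \textbf{113} (1981), 215--265.

\bibitem{BDG} E. Bombieri, E. De Giorgi and E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. \textbf{7} (1969), 243--268.

\bibitem{BDM} E. Bombieri, E. De Giorgi and M. Miranda, \emph{Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche}, Arch. Rational Mech. Anal. \textbf{32} (1969), 255--267.

\bibitem{BG} E. Bombieri and E. Giusti, \emph{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. \textbf{15} (1972), 24--46.

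\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{On a form of Bernstein's theorem}, Analyse math\'ematique et applications, Gauthier-Villars, 1988, 55--66.

\bibitem{CMS} O. Chodosh, C. Mantoulidis and F. Schulze, \emph{Generic regularity for minimizing hypersurfaces in dimensions 9 and 10}, arXiv:2302.02253.

\bibitem{EH} K. Ecker and G. Huisken, \emph{A Bernstein result for minimal graphs of controlled growth}, J. Differential Geom. \textbf{31} (1990), 397--400.

\bibitem{G} E. Giusti, \emph{Minimal surfaces and functions of bounded variation}, Birkh\"auser, 1984.

\bibitem{HS} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985), 102--129.

\bibitem{La} G. R. Lawlor, \emph{A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. \textbf{91} (1991), no. 446.

\bibitem{Li} F.-H. Lin, \emph{Minimality and stability of minimal hypersurfaces}, Bull. Austral. Math. Soc. \textbf{36} (1987), 209--214.

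\bibitem{Mo} J. Moser, \emph{On Harnack's theorem for elliptic differential equations}, Comm. Pure Appl. Math. \textbf{14} (1961), 577--591.

\bibitem{S1} L. Simon, \emph{A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom. \textbf{26} (1987), 327--335.

\bibitem{S2} L. Simon, \emph{Entire solutions of the minimal surface equation}, J. Differential Geom. \textbf{30} (1989), 643--688.

\bibitem{S3} L. Simon, \emph{A general asymptotic decay lemma for elliptic problems}, arXiv:0806.0462.

\bibitem{Ss} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. \textbf{88} (1968), 62--105.

\bibitem{YW} Y. Wang, \emph{Uniqueness of the Bombieri--De Giorgi--Giusti solution}, arXiv:2612.18813.

\bibitem{ZW} Z. Wang, \emph{Mean convex smoothing of mean convex cones}, Geom. Funct. Anal. \textbf{34} (2024), 263--301.

\bibitem{Y} Y. Yang, \emph{A growth gap for anisotropic minimal graphs}, arXiv:2609.08972.

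\bibitem{Z} J. J. Zhu, \emph{First stability eigenvalue of singular minimal hypersurfaces in spheres}, arXiv:1610.04816.

\end{thebibliography}

\end{document}
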